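\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
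\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}

\begin{document}

\title[Level and Hodge degree]{Level and Hodge degree of motivic representations of fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the integral cohomology, in any degree, of a smooth projective family over a complex curve, and let $\delta$ be the sum of the degrees of the steps of its Hodge filtration. We prove that if the monodromy is trivial mod $N\geq 3$, then $N$ divides $24\delta$. The constant is independent of the curve, the rank and the weight. The same congruence holds for $p$-adic summands cut out by correspondences, and for de Rham local systems on curves over $p$-adic fields. We deduce that a nontrivial motivic $p$-adic representation of rank $r$, on any curve of Euler characteristic $-\chi<0$, is nontrivial mod $p^n$ once $p^n>\max(2,2(r^3-r)\chi)$.
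\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of main results}
Litt \cite{litt1} proved that a nontrivial semisimple representation of $\pi_1(X)$ which comes from geometry cannot be trivial modulo a high power of a prime. His threshold is independent of the rank and the weight. It is extracted from the Galois action on $\pi_1(X)$, so it depends on the arithmetic of $X$. In this paper we find a restriction on the level which is independent of the rank, the weight, and the curve $X$ as well. It takes the form of a congruence.

Throughout, $p$ is a prime, $L$ is a finite unramified extension of $\Q_p$, and $\fo$ is its ring of integers. For a smooth connected curve $X$ we write $\overline X$ for the compactification, $D=\overline X\setminus X$, and $\chi=\deg\Omega^1_{\overline X}(D)$.

\begin{defn}
Let $(H,\nabla)$ be a logarithmic connection on $(\overline X,D)$ with nilpotent residues, and let $\Fil^\bullet$ be a Griffiths transverse filtration by subbundles. The \emph{Hodge degree} is
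$$\delta=\sum_{i\in\Z}\deg\Fil^iH.$$
The Hodge degree of a polarizable complex variation of Hodge structure with unipotent local monodromy is that of its canonical extension.
\end{defn}

Since $\deg H=0$, the sum is finite and is unchanged by shifting the filtration. It is the degree of the Griffiths line bundle. For $H^1$ of an abelian scheme it is the Faltings height.

\begin{defn}\label{motivic-defn}
Let $X$ be a complex curve. A representation $\rho:\pi_1(X)\to GL_r(\fo)$ is \emph{motivic} if there are a smooth projective morphism $\pi:Y\to X$ and an integer $i$ such that $\rho\otimes L$ is the monodromy of $e\cdot R^i\pi_*L$, where the idempotent endomorphism $e$ is an $L$-linear combination of relative algebraic correspondences.

For an embedding $\beta:L\to\CC$, the local system $\beta(e)\cdot R^i\pi_*\CC$ is a polarizable complex variation of Hodge structure. If its local monodromy is unipotent, we write $\delta_\beta(\rho)$ for its Hodge degree.
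\end{defn}

The local monodromy is always quasi-unipotent. It is therefore unipotent when $\rho$ is trivial mod $p^n$ and $p^n\geq3$. Our main result is the following.

\begin{theorem}\label{main-theorem}
Let $\rho$ be a motivic representation which is trivial mod $p^n$, with $p^n\geq 3$. Then
$$p^n\mid 24\,\delta_\beta(\rho)\qquad\text{for every }\beta:L\to\CC.$$
In particular, let $\pi:Y\to X$ be smooth and projective. If $\VV=R^i\pi_*\Z/\mathrm{torsion}$ is trivial mod $N\geq3$, then $N\mid 24\,\delta(\VV)$.
\end{theorem}

Hodge degrees are bounded in terms of the rank and the topology of $X$. So the theorem gives a form of Litt's result which is explicit and uniform in moduli.

\begin{corollary}\label{bound-cor}
Suppose $\chi>0$. If a nontrivial motivic representation of rank $r$ is trivial mod $p^n\geq3$, then
$$p^n\leq 2(r^3-r)\chi.$$
\end{corollary}

Here $r$ is the rank of $\rho$ itself. The rank of the ambient cohomology, the degree of the trace field of $\rho$, and the field of definition of $X$ do not appear. In rank two this gives statements about abelian varieties which are independent of the dimension.

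\begin{corollary}\label{rm-cor}
Let $E$ be a totally real field, and let $A/X$ be a non-isotrivial abelian scheme of relative dimension $[E:\Q]$ with an action of $\OO_E$. Let $\fp$ be a prime of $E$, unramified over $p$.
\begin{enumerate}
\item If $A(X)$ contains a point with annihilator $\fp^k$, then $p^{\lfloor k/2\rfloor}\leq12\chi$.
\item If $A$ is semistable along $D$ and $p>\max(3,\chi/2)$, then the monodromy group of $A[\fp]$ has order divisible by $p$. Hence it is reducible or contains a conjugate of $SL_2(\mathbb F_p)$.
\end{enumerate}
\end{corollary}

Theorem \ref{main-theorem} concerns complex varieties, but it is a consequence of the following statement over a $p$-adic field.

\begin{theorem}\label{local-theorem}
Let $K$ be a finite extension of $L$, and let $X/K$ be a smooth, geometrically connected curve. Let $\LL$ be a de Rham local system of free $\fo$-modules on $X$ with unipotent geometric monodromy along $D$. Let $\delta$ be the Hodge degree of the associated filtered connection (see Section \ref{lattices-section}). If $\LL/p^n$ is geometrically constant and $\delta\neq0$, then
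$$v_p(\delta)\geq n-\frac{2p-1}{(p-1)^2}.$$
In particular $p^n\mid24\delta$.
\end{theorem}

There is no hypothesis on the ramification of $K$, the reduction of $X$, or the Hodge--Tate weights. The theorem also applies to arithmetic representations not known to come from geometry: by Petrov \cite{petrov}, the endomorphisms of a geometrically absolutely irreducible local system on $X$ form a de Rham local system.

\subsection{Theoretical aspects and proofs}
A line bundle with a connection on a projective curve has degree zero in the coefficient ring. We prove Theorem \ref{local-theorem} by showing that the Griffiths line bundle $\GG$ has a connection modulo approximately $p^n$.

\emph{Step 1 (Section \ref{prelim-section}).} The local system $\LL$ determines two lattices $\MM_0\subset\MM$ over the de Rham period sheaf. This sheaf has no natural structure of algebra over the structure sheaf. However, let $\xi$ generate the kernel of Fontaine's map, and consider the integral structure generated by $\Ainf$ and $s=\xi/p^n$. Modulo $p^n$ it is a truncated polynomial ring in $s$ over $\hO^+/p^n$. Reducing $\MM/\MM_0$ in this integral structure gives a vector bundle mod $p^n$. It is a quotient of a trivial bundle, and its determinant is the reduction of a model of $\GG$. One can think of this as a period map mod $p^n$ with values in the affine Grassmannian.

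\emph{Step 2 (Section \ref{schwarz-section}).} We show that this period map is horizontal for an explicit operator
$$(\zeta_p-1)\,d+\Theta/s.$$
Here $\Theta$ is a matrix of logarithmic forms, obtained by Kummer theory from the monodromy mod $p^{2n}$. The de Rham hypothesis enters here: Galois acts trivially on a basis of $\MM_0/\xi\MM_0$, which allows one division by $s$. All estimates are in operator norms, so the loss of precision does not depend on the rank or the weight.

\emph{Step 3 (Section \ref{applications-section}).} Taking determinants gives local analytic connections on $\GG$ which agree modulo a high power of $p$. Their differences represent the Atiyah class of $\GG$. Duality on a semistable model then bounds $|\deg\GG|_p$.

\subsection{Comparison to existing results}
The bounds of Litt \cite{litt1,litt2} and Kadets--Litt \cite{kadets-litt} are independent of the rank and depend on the Galois action attached to $X$. Corollary \ref{bound-cor} depends only on the topology of $X$, but its bound for $n$ grows logarithmically with the rank. Litt also allows arbitrary subquotients of $R^i\pi_*\Z_p$, whereas Definition \ref{motivic-defn} asks for an algebraic projector. So neither result contains the other. The congruence of Theorem \ref{main-theorem} is uniform in both the rank and the curve.

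Nadel \cite{nadel} and Hwang--To \cite{hwang-to} bounded full level structures on abelian varieties over complex function fields, and Brunebarbe \cite{brunebarbe} treated integral variations of Hodge structure. Bakker--Tsimerman \cite{bakker-tsimerman} proved the geometric torsion conjecture under real multiplication. Looper--Yap \cite{looper-yap} have proved it in general in characteristic zero; see also Gao--Gu \cite{gao-gu}. These bounds for abelian varieties involve only the genus or gonality of $\overline X$, which is better than our dependence on $\chi$. They also involve the dimension of the abelian variety, which Corollary \ref{rm-cor} does not. None of these results is a congruence.

The main inputs are the relative $p$-adic Hodge theory of Scholze \cite{scholze}, Liu--Zhu \cite{liu-zhu} and Diao--Lan--Liu--Zhu \cite{dllz}. In weight one, the map of Step 1 is a reduction of the Hodge--Tate period map of \cite{scholze-torsion}. The decompletion in Step 2 is the method of Tate and Sen \cite{tate,sen}, as used for small representations by Faltings \cite{faltings} and Morrow--Tsuji \cite{morrow-tsuji}. The inseparability of congruence covers at $p$ was exploited, for a different purpose, by Farb--Kisin--Wolfson \cite{fkw}. The weighted sum of Chern classes defining $\delta$ also appears in work announced by Pan and Petrov on characteristic classes of $p$-adic local systems; we do not use that work.

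\section{Preliminaries on de Rham local systems and some associated rings}\label{prelim-section}

We keep the hypotheses of Theorem \ref{local-theorem} until the end of its proof. We assume $n\geq1$, and write $r$ for the rank of $\LL$.

\subsection{Basic definitions}
Let $C=\widehat{\overline K}$ and $c=1/(p-1)$. Fix $\epsilon=(1,\zeta_p,\dots)\in\OO_C^\flat$, and put
$$\mu=[\epsilon]-1,\qquad\tilde\lambda=[\epsilon^{1/p}]-1,\qquad\xi=\mu/\tilde\lambda,\qquad\lambda=\theta(\tilde\lambda)=\zeta_p-1.$$
The element $\xi$ generates the kernel of Fontaine's map $\theta$. Fix compatible rational powers $p^a\in C$ of $p$. Let $\varpi^a$ be the corresponding Teichm\"uller elements, so that $\theta(\varpi^a)=p^a$. Since $L$ is unramified, $\fo\subset\Ainf(\OO_C)$.

\begin{defn}
Let $(S,S^+)$ be a perfectoid affinoid $C$-algebra and $m\geq1$. Put
$$B_m(S)=\Ainf(S^+)[1/p]/\xi^m,\qquad s=\xi/p^n.$$
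Let $A_m(S^+)\subset B_m(S)$ be the subring generated by $\Ainf(S^+)$ and $s$.
\end{defn}

\begin{lemma}\label{ring-lemma}
Write $A=A_m(S^+)$ and $B=B_m(S)$.
\begin{enumerate}
\item We have $A\cap s^iB=s^iA$, and $s^iA/s^{i+1}A\simeq S^+$ for $0\leq i<m$. In particular $A$ is $p$-adically complete.
\item There is a functorial isomorphism $A/p^n\simeq(S^+/p^n)[s]/s^m$, under which $y\in\Ainf(S^+)$ maps to the constant $\theta(y)$.
\item We have $\varpi A=pA$ and $\tilde\lambda A=\varpi^cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $y=\sum y_js^j$ with $y_j\in\Ainf(S^+)$. If $\theta(y_0)=0$, then $y_0$ is divisible by $\xi=p^ns$, so $y\in sA$. Thus $A/sA=S^+$ and $A\cap sB=sA$. The other assertions follow by induction on $i$, using $s^iB/s^{i+1}B\simeq S$.

(2) The map $\Ainf(S^+)\to A/p^n$ kills $\xi$. It therefore induces a map $(S^+/p^n)[s]/s^m\to A/p^n$. By (1), this is bijective on $s$-adic graded pieces.

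(3) We have $\varpi-p\in\xi\Ainf\subset p^nsA$, and $s$ is nilpotent. This gives the first equality. Next, $\tilde\lambda\equiv[\epsilon^{1/p}-1]\bmod p$, and $\epsilon^{1/p}-1$ has valuation $c\leq1$. So $\tilde\lambda/\varpi^c\in A$. This element is a unit because its image in $S^+$ is a unit.
\end{proof}

\subsection{The two lattices}\label{lattices-section}
Let $Z$ be the pro-Kummer-\'etale site of $(\overline X_C,D)$. It carries the sheaves $\hO^+\subset\hO$ and $\mathbb B^+_{\mathrm{dR}}$. Let $\mathbb A_m\subset\mathbb B_{\mathrm{dR}}^+/\xi^m$ be the sheaf defined by the rings $A_m$. Put $\MM=\LL\otimes_\fo\mathbb B^+_{\mathrm{dR}}$.

We use the following known result.

\begin{theorem}\label{dllz-theorem}
The local system $\LL$ has an associated filtered logarithmic connection $(H,\nabla,\Fil^\bullet)$ of rank $r$ on $\overline X$. Its residues are nilpotent, and it is the unique such extension of its restriction to $X$. The sheaf
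$$\MM_0=(H\otimes\OO\mathbb B^+_{\mathrm{dR},\log})^{\nabla=0}$$
is a locally free $\mathbb B^+_{\mathrm{dR}}$-lattice in $\MM[1/\xi]$, and
$$\MM_0/\xi\MM_0=H\otimes\hO,\qquad\operatorname{im}(\MM_0\cap\xi^i\MM\to\MM_0/\xi\MM_0)=\Fil^iH\otimes\hO.$$
\end{theorem}

The connection and its comparison with $\LL$ are given by \cite[Theorem 3.9]{liu-zhu} and \cite[Theorems 1.7 and 3.2.12, Corollary 3.4.21]{dllz}. The description of the lattices is \cite[Theorem 7.2 and Proposition 7.9]{scholze}; for the logarithmic form see also \cite[\S4]{camargo} and \cite[\S4]{shao}. These sources use $\Z_p$-coefficients. We take the direct summand on which the two actions of $\fo$ agree.

After a Tate twist, which does not change $\delta$, we may assume that $\Fil^0H=H$ and $\Fil^{w+1}H=0$ for some $w\geq1$. Then
$$\xi^w\MM\subset\MM_0\subset\MM.$$
Put $Q=\MM/\MM_0$, and let $Q_i$ be the kernel of $\xi^i$ on $Q$. By the theorem,
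\begin{equation}\label{Q-graded}
Q_i/Q_{i-1}\simeq\Fil^iH\otimes\hO\qquad(1\leq i\leq w).
\end{equation}
Likewise, the images of the $\MM\cap\xi^{-i}\MM_0$ give a filtration of $\MM/\xi\MM$ with graded pieces $\gr^iH\otimes\hO$. Set
$$\GG=\bigotimes_{i=1}^w\det\Fil^iH,\qquad h=\sum_{i=1}^w\operatorname{rank}\Fil^iH.$$
Then $\delta=\deg\GG$. From now on $m=w+1$, and we drop it from the notation.

Let $y$ be a point of the Berkovich space of $\overline X_C$. We will take fibers at a geometric point $\bar y$ above it. These are modules over a field $\Omega$, or over its period rings, with a semilinear action of a group $G$:
\begin{itemize}
\item If $y\notin D$, then $\Omega$ is the completed algebraic closure of the completed residue field at $y$, and $G$ is the absolute Galois group of that residue field.
\item If $y\in D$, then $\bar y$ is a logarithmic geometric point, $\Omega=C$, and $G$ is the inertia group, acting trivially on $\Omega$.
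\end{itemize}

\subsection{The period map modulo $p^n$}
Fix a trivialization $\LL/p^n\simeq(\fo/p^n)^r$ on $Z$, and put
$$V=(\fo[s]/s^w)^r.$$
Let $J$ be the $\fo$-linear endomorphism of $V$ which discards the constant term and divides by $s$. It is nilpotent and commutes with $M_r(\fo)$.

Let $Q^+$ be the image of $\LL\otimes_\fo\mathbb A$ in $Q$. By Lemma \ref{ring-lemma}(2), we have a surjection of $\hO^+/p^n$-modules
$$\Phi:V\otimes_\fo\hO^+/p^n\longrightarrow Q^+/p^n.$$

\begin{prop}\label{flat-prop}
Each sheaf $(Q^+\cap Q_i)/(Q^+\cap Q_{i-1})$ is a locally free $\hO^+$-lattice in $\Fil^iH\otimes\hO$. Let $\GG^+\subset\GG\otimes\hO$ be the product of their determinants. Then $Q^+/p^n$ is locally free of rank $h$ over $\hO^+/p^n$, with determinant $\GG^+/p^n$.
\end{prop}

\begin{proof}
We show by descending induction that $Q^+\cap Q_i$ is locally finitely generated over $\mathbb A$. This is clear for $i=w$.

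Let $g_1,\dots,g_k$ be local generators of $Q^+\cap Q_i$. Since $Q^+[1/p]=Q$, their images span the vector bundle $Q_i/Q_{i-1}$. Pass to the rational subsets on which one maximal minor dominates the others. After renumbering, Cramer's rule shows that the images of $g_1,\dots,g_t$ form a basis of $Q_i/Q_{i-1}$, and that the other images are $\hO^+$-linear combinations of these. This proves the assertion about the graded piece.

Subtracting lifts of these combinations, we may assume that $g_j\in Q_{i-1}$ for $j>t$. Since $\mathbb A/s=\hO^+$, the module $Q^+\cap Q_{i-1}$ is generated by
$$sg_1,\dots,sg_t,g_{t+1},\dots,g_k.$$
This completes the induction. The graded pieces have no $p$-torsion, so the filtration stays exact mod $p^n$. This gives the last assertion.
\end{proof}

\begin{remark}\label{valuation-remark}
The same induction works over a ring $R$ with an element $s$ such that $R/sR$ is a valuation ring. Suppose a finitely generated $R$-module has a finite filtration whose graded pieces are torsion-free $R/sR$-modules. Then these pieces are finite free.
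\end{remark}

We thus have a surjection $\det\Phi:\bigwedge^hV\otimes\hO^+/p^n\to\GG^+/p^n$, defined on all of $Z$. By the proposition, these constructions commute with passage to geometric points.

At a geometric point, write $T$ for the fiber of $\LL$, and put $A=A(\OO_\Omega)$ and $B=B(\Omega)$. Choose a basis $\mathbf e$ of $T$ lifting the trivialization mod $p^n$. Let $M_0\subset T\otimes B$ be the image of the fiber of $\MM_0$, and put
$$\Lambda=M_0\cap(T\otimes A).$$
Then $\Lambda$ contains $s^w(T\otimes A)$. Its image in $V\otimes\OO_\Omega/p^n$ is
$$W=\ker\Phi_{\bar y},$$
which is a direct summand of corank $h$.

\begin{lemma}\label{division-lemma}
Let $v\in\xi M_0\cap(T\otimes A)$. Then $v=sv'$ for some $v'\in T\otimes A$, and every such $v'$ lies in $\Lambda$.
\end{lemma}

\begin{proof}
Existence is Lemma \ref{ring-lemma}(1). We also have $v=sv''$ with $v''\in M_0$. The difference $v'-v''$ is killed by $s$, so it lies in $s^w(T\otimes B)\subset M_0$.
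\end{proof}

\section{A differential equation for the period map}\label{schwarz-section}

Write the geometric monodromy as $\rho(\sigma)=1+p^na(\sigma)$. Modulo $p^n$, the function $a$ is a homomorphism. It defines a class in $H^1(X_C,M_r(\fo/p^n))$ which does not depend on $\mathbf e$.

Expand this class in a $\Z_p$-basis $N_k$ of $M_r(\fo)$, and identify $\Z/p^n$ with $\mu_{p^n}$ using $\epsilon$. Zariski locally on $\overline X_C$, the coefficients are the Kummer classes of rational functions $u_k$ which are invertible away from $D$. Define
$$\Theta=\sum_kN_k\dlog u_k.$$
Another choice of the $u_k$ changes $\Theta$ by $p^n$ times a form of the same kind. At a point of $D$, the residue of $\Theta$ is congruent mod $p^n$ to the value of $a$ on a generator of inertia.

\subsection{Decompletion}
Let $\eta$ be a point of type 2, with completed residue field $F$. It is the generic point of a component of the special fiber of a semistable model. Choose an invertible \'etale coordinate $x$ on the model near that generic point. Then $\OO_F$ is the $p$-adic completion of an ind-\'etale $\OO_C[x^{\pm1}]$-algebra, and $\partial=x\,d/dx$ preserves $\OO_F$.

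For a $1$-form $\omega$, put $\|\omega\|_\eta=|\omega(\partial)|$. This is independent of $x$. Since $|F|=|C|$, we have $\|\dlog u\|_\eta\leq1$ for every $u\in F^\times$.

Let $\kappa:G\to\Z_p$ be the Kummer character of $x$, let $G_\infty$ be its kernel, and choose $\gamma\in G$ with $\kappa(\gamma)=1$. The field $F_\infty=\Omega^{G_\infty}$ is perfectoid, and
$$\OO_{F_\infty}=\widehat{\bigoplus}_{j\in\Z[1/p]\cap[0,1)}\OO_Fx^j.$$
Write $F_\infty=F\oplus F'$, where $F'$ collects the terms with $j\neq0$. The operator $\gamma-1$ is zero on $F$ and bijective on $F'$. By almost purity, the groups $H^1(G_\infty,\OO_\Omega)$ and $H^1(G_\infty,T\otimes\OO_\Omega)$ are killed by $p^\nu$ for every rational $\nu>0$.

Put $\mathsf X=[x^\flat]$. By \'etaleness, $\OO_F$ lifts uniquely to a $p$-completely ind-\'etale $A(\OO_C)[\mathsf X^{\pm1}]$-algebra $R$, with a map to $A(\OO_{F_\infty})$. Checking on $s$-adic graded pieces gives
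$$A^{G_\infty}=A(\OO_{F_\infty})=R\oplus R',\qquad R'=\widehat{\bigoplus}_{j\neq0}R\,\mathsf X^j.$$

Uniqueness of \'etale lifts has three further consequences. First, $\gamma$ preserves $R$. Second, $R/p^n=(\OO_F/p^n)[s]/s^m$ inside $A/p^n$. Third, let $\partial$ also denote the derivation $\mathsf X\,d/d\mathsf X$ of $R$, which acts coefficientwise mod $p^n$. Then
\begin{equation}\label{gamma-formula}
\gamma(z)\equiv z+\mu\,\partial z\pmod{\mu^2R}\quad(z\in R),\qquad\text{where }\mu=p^n\tilde\lambda s.
\end{equation}
Indeed, both sides are ring homomorphisms to $R/\mu^2$ which agree on $\mathsf X$ and mod $s$.

\begin{lemma}\label{inverse-lemma}
The operator $\gamma-1$ is bijective on $R'[1/p]$, and its inverse maps $R'$ into $\varpi^{-c}R'$.
\end{lemma}

\begin{proof}
On the coefficient of $\mathsf X^j$, the operator is $([\epsilon^j]-1)+[\epsilon^j](\gamma-1)$. For $j\notin\Z$, the element $[\epsilon^j]-1$ divides $\tilde\lambda$. By \eqref{gamma-formula}, the operator is therefore $[\epsilon^j]-1$ times a unipotent automorphism of $R$. Now apply Lemma \ref{ring-lemma}(3).
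\end{proof}

\begin{lemma}\label{kummer-lemma}
\begin{enumerate}
\item Let $u\in F^\times$ have Kummer character $\kappa_u:G\to\Z_p$. Then $\kappa_u-(\partial u/u)\kappa$ is the coboundary of an element of $\Omega$.
\item Let $z\in F$, $z'\in\Omega$ and $b\in\Q$. If $\kappa(\sigma)z\equiv(\sigma-1)z'\bmod p^b\OO_\Omega$ for all $\sigma\in G$, then $z\in p^b\OO_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After scaling by a constant, we may assume that $u$ is a unit of $\OO_F$. Lift it to $\tilde u\in R$. Modulo $\xi^2$, write $[u^\flat]/\tilde u=1+\mu z'$ with $z'\in\Omega$. Applying $\sigma$ and using \eqref{gamma-formula} gives
$$(\sigma-1)z'=\kappa_u(\sigma)-\kappa(\sigma)\,\partial u/u.$$

(2) The element $z'$ is $G_\infty$-invariant mod $p^b$. For any $\nu>0$, it is therefore congruent mod $p^{b-\nu}$ to an element of $F_\infty$. Take $\sigma=\gamma$ and apply the projection $F_\infty\to F$. This projection preserves integrality and kills the image of $\gamma-1$. We get $z\in p^{b-\nu}\OO_F$ for all $\nu>0$.
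\end{proof}

\begin{prop}\label{decompletion-prop}
Let $b$ be rational, with $0<b<n-c$. There is a $G_\infty$-invariant basis $\mathbf f$ of $T\otimes A$ such that $\mathbf f\equiv\mathbf e\bmod\varpi^b$ and
$$\gamma\mathbf f=\mathbf f\,(1+p^n\Theta'),\qquad\Theta'\in M_r(R),\qquad\Theta'\equiv\Theta(\partial)\bmod\varpi^b.$$
Moreover, $\gamma-1$ is nilpotent on $\mathbf f\cdot R^r$.
\end{prop}

\begin{proof}
Define $\nu>0$ by $b=n-c-2\nu$.

\emph{Descent to $F_\infty$.} By d\'evissage, $\varpi^\nu$ kills $H^1(G_\infty,T\otimes A)$. The basis $\mathbf e$ is invariant mod $p^n$, so $\varpi^\nu\mathbf e$ is congruent mod $p^n$ to a $G_\infty$-invariant tuple. Dividing by $\varpi^\nu$ gives a $G_\infty$-invariant basis congruent to $\mathbf e$ mod $\varpi^{n-\nu}$. In this basis, $\gamma$ has a matrix $U\in1+\varpi^{n-\nu}M_r(R\oplus R')$.

\emph{Descent to $R$.} Suppose that $U=1+U_1+U_2$, where
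$$U_1\in\varpi^{n-\nu}M_r(R),\qquad U_2\in\varpi^tM_r(R'),\qquad t\geq n-\nu.$$
By Lemma \ref{inverse-lemma}, we can solve $(1-\gamma)P_1=U_2$ with $P_1\in\varpi^{t-c}M_r(R')$. Then
$$(1+P_1)^{-1}\,U\,\gamma(1+P_1)\equiv1+U_1\pmod{\varpi^{t+(n-\nu-c)}}.$$
Since $n-\nu-c>0$, iterating this step converges. We obtain a $G_\infty$-invariant basis $\mathbf f=\mathbf eP$ with $P\equiv1\bmod\varpi^{n-c-\nu}$, in which $\gamma$ has matrix
$$U=1+p^n\Theta',\qquad\Theta'\in\varpi^{-\nu}M_r(R).$$

\emph{Identification of $\Theta'$.} Write $\sigma\mathbf f=\mathbf fU_\sigma$. The cocycle relation and \eqref{gamma-formula} give
$$U_\sigma\equiv1+p^n\kappa(\sigma)\Theta'\pmod{\varpi^{2n-2\nu}}.$$
We also have $\rho(\sigma)\sigma(P)=PU_\sigma$, that is,
$$\sigma(P)-P=P(U_\sigma-1)-p^na(\sigma)\sigma(P).$$
Dividing by $p^n$, we find
$$(\sigma-1)\frac{P-1}{p^n}\equiv\kappa(\sigma)\Theta'-a(\sigma)\pmod{\varpi^b}.$$
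All terms have entries in $\varpi^{-c-\nu}A$, and $b+c+\nu<n$. So Lemma \ref{ring-lemma}(2) allows us to compare coefficients of powers of $s$.

By Lemma \ref{kummer-lemma}(1), $a$ is congruent mod $p^n$ to $\kappa\,\Theta(\partial)$ plus a coboundary. Apply Lemma \ref{kummer-lemma}(2) to each coefficient. It shows that, mod $p^b$, the constant coefficient of $\Theta'$ is $\Theta(\partial)$ and the others vanish. In particular, $\Theta'$ is integral.

\emph{Nilpotence.} It suffices to work mod $s$. The module $T\otimes\Omega$ is a successive extension of $r$ copies of $\Omega$, by the filtration on $\MM/\xi\MM$ described in Section \ref{lattices-section}. So $(T\otimes\Omega)^{G_\infty}$ is a successive extension of $r$ copies of $F\oplus F'$. Its subspace of vectors killed by a power of $\gamma-1$ therefore has dimension $r$ over $F$.

On the other hand, $(T\otimes\Omega)^{G_\infty}=\mathbf fF^r\oplus\mathbf f(F')^r$, and both summands are $\gamma$-stable. On the second, $\gamma-1$ is injective, by Lemma \ref{inverse-lemma} and the inequality $n>c$. So the subspace in question is $\mathbf fF^r$.
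\end{proof}

\subsection{Horizontality}
Consider the operator
$$\nabla^V=\lambda\partial+J\Theta(\partial)\qquad\text{on }V\otimes\OO_F.$$
It is a $\lambda$-connection, meaning that $\nabla^V(zv)=\lambda\,\partial z\cdot v+z\nabla^Vv$. It extends to $\bigwedge^hV\otimes\OO_F$ by the Leibniz rule.

\begin{theorem}\label{horizontal-theorem}
For every rational $b$ with $0<b<n-c$, the kernel of
$$\det\Phi_{\bar\eta}:\textstyle\bigwedge^hV\otimes\OO_F\longrightarrow\GG^+_{\bar\eta}/p^b$$
is stable under $\nabla^V$.
\end{theorem}

\begin{proof}
Take $\mathbf f$ as in Proposition \ref{decompletion-prop}, and put
$$\Lambda_0=\{z\in R^r:\mathbf fz\in\Lambda\}.$$
Let $W_0$ be the image of $\Lambda_0$ in $V\otimes\OO_F/p^b$. We use the following observation twice. Let $H'$ be a finite-dimensional $F$-vector space. If a vector in $H'\otimes_F\Omega$ is fixed by $G_\infty$ and killed by a power of $\gamma-1$, then it lies in $H'$.

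\emph{The module $W_0$ descends $W$.} Embed $R^r/\Lambda_0$ in $Q_{\bar\eta}$, and give it the induced filtration. By \eqref{Q-graded} and the observation, its graded pieces lie in the spaces $\Fil^iH\otimes F$. By Remark \ref{valuation-remark}, they are finite free $\OO_F$-modules, of total rank at most $h$. So $W_0$ is a direct summand of $V\otimes\OO_F/p^b$ of corank at most $h$.

Since $\mathbf f\equiv\mathbf e\bmod\varpi^b$, the module $W_0$ is contained in $W/p^b$, which has corank $h$. Hence
\begin{equation}\label{descent-eq}
W_0\otimes_{\OO_F}\OO_\Omega=W/p^b,\qquad W_0=(W/p^b)\cap(V\otimes\OO_F/p^b).
\end{equation}

\emph{The module $W_0$ is stable.} Lift an element of $W_0$ to $z\in\Lambda_0$. Since $s^wR^r\subset\Lambda_0$, we may assume that the reduction $\bar z$ of $z$ mod $p^n$ has degree less than $w$ in $s$.

By the observation, the image of $\mathbf fz$ in $M_0/\xi M_0=H\otimes\Omega$ is fixed by $\gamma$. So $(\gamma-1)(\mathbf fz)\in\xi M_0$. By \eqref{gamma-formula}, the vector
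$$p^{-n}(\gamma-1)(\mathbf fz)=\mathbf f\,\big(\Theta'\gamma(z)+p^{-n}(\gamma-1)z\big)$$
is integral, and its reduction mod $\varpi^b$ is
$$\Theta(\partial)\bar z+\lambda s\,\partial\bar z.$$
By Lemma \ref{division-lemma}, this vector is $s$ times an element of $\Lambda$. Dividing by $s$ gives
$$J\Theta(\partial)\bar z+\lambda\,\partial\bar z\in W/p^b.$$
By \eqref{descent-eq}, it follows that $\nabla^VW_0\subset W_0$.

Finally, \eqref{descent-eq} shows that the kernel in the statement is the preimage of $W_0\wedge\bigwedge^{h-1}(V\otimes\OO_F/p^b)$. This is stable by the Leibniz rule.
\end{proof}

\subsection{The cusps}
Over $\OO_C/p^n$, a nilpotent endomorphism can have nonzero trace on an invariant direct summand. So the residues require a separate argument.

\begin{prop}\label{cusp-prop}
Let $y\in D$, let $\gamma_y$ generate inertia, and put $\mathbf N=(\rho(\gamma_y)-1)/p^n$. Then $J\mathbf N$ preserves $W=\ker\Phi_{\bar y}$, and it has trace zero on $(V\otimes\OO_C/p^n)/W$.
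\end{prop}

\begin{proof}
Inertia acts $B$-linearly, preserves $M_0$, and acts trivially on $M_0/\xi M_0=H_y$. So $\mathbf NM_0\subset\xi M_0$.

The matrix $\mathbf N$ is nilpotent. Put $T_i=\ker\mathbf N^i$, which is a direct summand of $T$. Let $W_i\subset W$ be the image of $\Lambda\cap(T_i\otimes A)$. Remark \ref{valuation-remark}, applied to the image of $T_i\otimes A$ in $Q_{\bar y}$, shows that $W_i$ is a direct summand of $V\otimes\OO_C/p^n$.

Lift an element of $W_i$ to $v\in\Lambda\cap(T_i\otimes A)$, with reduction $\bar v$ of degree less than $w$. By Lemma \ref{division-lemma}, we can write $\mathbf Nv=sv'$ with $v'\in\Lambda\cap(T_{i-1}\otimes A)$. The image of $v'$ in $V\otimes\OO_C/p^n$ is $J\mathbf N\bar v$. Thus $J\mathbf NW_i\subset W_{i-1}$.

So $J\mathbf N$ is strictly triangular in a suitable basis of $W$. It is also strictly triangular in the monomial basis of $V$. Both traces vanish, and hence so does the trace on the quotient.
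\end{proof}

\section{Applications to de Rham and motivic representations}\label{applications-section}

\subsection{Main results}
We need two more lemmas. The first turns approximate connections into a congruence.

\begin{lemma}\label{atiyah-lemma}
Let $\mathscr L$ be a line bundle on $\overline X_C$, and let $\{U\}$ be a finite affinoid cover. Let $\nabla_U$ be a holomorphic connection on $\mathscr L|_U$, and let $t\in\Q$. Suppose that
$$\|\nabla_U-\nabla_{U'}\|_\eta\leq p^{-t}$$
at every point $\eta\in U\cap U'$ of type 2. Then $|\deg\mathscr L|_p\leq p^{-t}$.
\end{lemma}

\begin{proof}
Choose a semistable model $\mathfrak X$ over $\OO_C$ in which every $U$ is the generic fiber of a formal open set \cite{bosch}. Its dualizing sheaf $\omega_{\mathfrak X}$ is invertible, and its special fiber is reduced. So a form on $U\cap U'$ is a section of $p^t\omega_{\mathfrak X}$ if it has norm at most $p^{-t}$ at the generic points of the components.

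The class of the cocycle $\nabla_U-\nabla_{U'}$ therefore lies in the image of $p^tH^1(\mathfrak X,\omega_{\mathfrak X})$. By Grothendieck duality, its trace lies in $p^t\OO_C$. But this class is the Atiyah class of $\mathscr L$, whose trace is $\pm\deg\mathscr L$.
\end{proof}

The second lemma approximates $\det\Phi$ by analytic sections. It uses the following theorem of Ax \cite{ax}. Let $F$ be a complete valued extension of $\Q_p$, and let $z\in\widehat{\overline F}$. If $v_p(\sigma z-z)\geq t$ for all $\sigma\in\operatorname{Gal}(\overline F/F)$, then some $z_0\in F$ satisfies
$$v_p(z-z_0)\geq t-\frac{p}{(p-1)^2}.$$

\begin{lemma}\label{cover-lemma}
Let $b$ be rational, with $0<b<n-p/(p-1)^2$. Then $\overline X_C$ has a finite cover by affinoids $U$, each equipped with the following.
\begin{enumerate}
\item A choice of $\Theta$ on $U$.
\item An $\fo$-linear map $\tau_U:\bigwedge^hV\to\GG(U)$ which, at every geometric point, takes values in $\GG^+$ and agrees with $\det\Phi$ mod $p^b$.
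\item An element $v_U\in\bigwedge^hV$ such that $\tau_U(v_U)$ generates $\GG^+$ at every geometric point.
\end{enumerate}
We may also assume that $U\cap D$ is empty, or is a single point cut out by a function $z_U$.
\end{lemma}

\begin{proof}
Fix a basis of $\bigwedge^hV$, an element $v$ of this basis, and a Berkovich point $y$. Since $\det\Phi(v)$ is a global section, a lift of it to $\GG^+_{\bar y}$ is Galois invariant mod $p^n\GG^+_{\bar y}$. By Ax's theorem and approximation, it is congruent mod $p^{b'}$, for some $b'>b$, to the value of an analytic section $\tau(v)$ defined near $y$. If $y\in D$, this is immediate because $\Omega=C$.

The congruence mod $p^b$ persists near $y$. To see this, cover an affinoid neighborhood of $y$ by finitely many affinoid perfectoid objects of $Z$ on which $\GG^+$ is trivial and $\det\Phi(v)$ lifts. On each of them, the difference between $\tau(v)$ and the lift is a function. The locus where this function has absolute value at least $p^{-b}$ is compact. Its image in the Berkovich space is closed and does not contain $y$.

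Do this for every basis vector, and shrink the neighborhood so that $\Theta$ and $z_U$ exist. By compactness, finitely many such neighborhoods cover $\overline X_C$. Finally, subdivide each into the rational subsets on which one of the sections $\tau(v)$ dominates the others. Since $\det\Phi$ is surjective, the dominant section generates $\GG^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local-theorem}]
We have $c+p/(p-1)^2=(2p-1)/(p-1)^2$. We may assume that $n$ exceeds this number, since otherwise the inequality is trivial. Choose a rational $b$ with
$$c<b<n-\frac p{(p-1)^2}.$$
Then $b<n-c$, so Theorem \ref{horizontal-theorem} applies.

Take a cover as in Lemma \ref{cover-lemma}, and extend each $\tau_U$ linearly. Define a logarithmic $\lambda$-connection $\nabla_U$ on $\GG|_U$ by
$$\nabla_U\big(\tau_U(v_U)\big)=\tau_U(J\Theta\cdot v_U),$$
where $J\Theta$ acts on $\bigwedge^hV$ as a derivation.

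Let $\eta\in U$ be of type 2, and let $v\in\bigwedge^hV\otimes\OO_F$. Write $\tau_U(v)=z\,\tau_U(v_U)$ with $z\in\OO_F$. Then $v-zv_U$ is in the kernel of $\det\Phi_{\bar\eta}$ mod $p^b$. By Theorem \ref{horizontal-theorem}, so is $\nabla^V(v-zv_U)$. This says that
$$\nabla_U(\partial)\big(\tau_U(v)\big)\equiv\tau_U(\nabla^Vv)\pmod{p^b}.$$
Thus, mod $p^b$, the operator $\nabla_U(\partial)$ is the one induced by $\nabla^V$ on the image of $\det\Phi_{\bar\eta}$. This description does not involve $U$, because $\Theta(\partial)$ is well defined mod $p^n$. Hence
$$\|\nabla_U-\nabla_{U'}\|_\eta\leq p^{-b}\qquad\text{for }\eta\in U\cap U'\text{ of type 2}.$$

Now suppose $U$ contains a point $y\in D$, and let $r_U$ be the residue of $\nabla_U$ there. Modulo $p^b$, it is the trace of $J\mathbf N$ on the quotient by $W$. So $r_U\in p^b\OO_C$ by Proposition \ref{cusp-prop}. For such $U$, replace $\nabla_U$ by $\nabla_U-r_U\dlog z_U$. This removes the pole. It preserves the estimate above, since $\|\dlog z_U\|_\eta\leq1$.

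The operators $\lambda^{-1}\nabla_U$ are now holomorphic connections. They satisfy the hypothesis of Lemma \ref{atiyah-lemma} with $t=b-c$, so $v_p(\delta)\geq b-c$. Letting $b$ increase gives the stated inequality.

The number $(2p-1)/(p-1)^2$ equals $3$ for $p=2$, equals $5/4$ for $p=3$, and is less than $1$ for $p\geq5$. Since $v_p(\delta)$ is an integer, it is at least $n-3$, $n-1$ and $n$ in these three cases. This is the assertion $p^n\mid24\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-theorem}]
Let $k\subset\CC$ be a finitely generated field over which $X$, $Y$, $\pi$ and the correspondences occurring in $e$ are defined. Extend $\beta$ to an isomorphism $j:\overline{\Q}_p\simeq\CC$. The fields $j^{-1}(k)$ and $L$ lie in a finite extension $K$ of $\Q_p$.

On $X_K$ we have the local system $e\cdot R^i\pi_*L$. Its geometric monodromy is identified with $\rho\otimes L$ by $j$. The stabilizer of the lattice defining $\rho$ is open in $\pi_1(X_K)$ and contains the geometric fundamental group. After enlarging $K$, this lattice therefore defines an $\fo$-local system $\LL$ on $X_K$.

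By the relative comparison theorem \cite[Theorem 8.8]{scholze}, the local system $R^i\pi_*\Q_p$ is de Rham, and its filtered connection is the Gauss--Manin connection. The comparison commutes with correspondences. Indeed, horizontal endomorphisms can be compared at a single classical point. There the comparison isomorphism respects cup products, Poincar\'e duality and cycle classes \cite[\S3]{betts-stix}.

So the filtered connection attached to $\LL$ on $X_K$ is $e\cdot H^i_{\mathrm{dR}}(Y_K/X_K)$. By Theorem \ref{dllz-theorem}, $H$ is its canonical extension. Extending scalars along $j$ gives the canonical extension of the variation $\beta(e)\cdot R^i\pi_*\CC$ on the original complex curve. Hence $\delta=\delta_\beta(\rho)$, and Theorem \ref{local-theorem} applies.

For the last assertion, take $e=1$ and apply the first assertion to each prime power $p^n\geq3$ dividing $N$. The remaining prime power, $2$, divides $24$.
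\end{proof}

\subsection{Explicit bounds}
We include a proof of the following standard inequality of Arakelov type.

\begin{lemma}\label{arakelov-lemma}
If $\chi>0$ and $H$ has rank $r$, then $\delta\leq(r^3-r)\chi/12$.
\end{lemma}

\begin{proof}
Every $\nabla$-stable subbundle has degree zero, since the residues are nilpotent. So no proper nonzero step of the Harder--Narasimhan filtration of $H$ is $\nabla$-stable. Let $\mu_1\geq\dots\geq\mu_r$ be the slopes of $H$, counted with multiplicity. Considering second fundamental forms gives $\mu_j-\mu_{j+1}\leq\chi$. Since $\sum\mu_j=0$, a subbundle of rank $k$ has degree at most
$$\sum_{j\leq k}\mu_j=\frac1r\sum_{j\leq k<l}(\mu_j-\mu_l)\leq\frac{k(r-k)}2\chi.$$
A subbundle which occurs twice in the filtration $\Fil^\bullet$ is $\nabla$-stable by transversality, so it contributes nothing to $\delta$. Summing the bound over $k=1,\dots,r-1$ gives the result.
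\end{proof}

For a polarizable variation, every $\Fil^iH$ has nonnegative degree. If all these degrees vanish, then the Higgs field is zero and the monodromy is unitary. Both facts follow from the polystability of the associated Higgs bundle \cite{simpson}.

\begin{proof}[Proof of Corollary \ref{bound-cor}]
Suppose that $p^n>2(r^3-r)\chi$. Then $0\leq24\delta_\beta(\rho)<p^n$ for every $\beta$. By Theorem \ref{main-theorem}, every $\delta_\beta(\rho)$ vanishes, so every $\beta\circ\rho$ is unitary.

Let $g\in\pi_1(X)$. The eigenvalues of $\rho(g)$ are algebraic integers, since they are eigenvalues on $R^i\pi_*\Z$. All their complex conjugates have absolute value one, so they are roots of unity. By unitarity, $\rho(g)$ is semisimple, so it has finite order. But the group $1+p^nM_r(\fo)$ is torsion-free. Hence $\rho$ is trivial.
\end{proof}

\begin{corollary}\label{image-cor}
Let $\rho$ be motivic with unipotent local monodromy, and let $p\geq5$. If $p\nmid\delta_\beta(\rho)$ for some $\beta$, then the image of $\rho$ mod $p$ has order divisible by $p$.
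\end{corollary}

\begin{proof}
Pull back to the cover which trivializes $\rho$ mod $p$. This multiplies $\delta_\beta(\rho)$ by the order of the image. Now apply Theorem \ref{main-theorem} with $n=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rm-cor}]
The monodromy representation $\rho$ on $T_\fp A$ is motivic of rank two over $\fo=\OO_{E,\fp}$, and it has trivial determinant. Since $A$ is not isotrivial, $\rho$ has infinite image and $\chi>0$.

(1) In a suitable basis, $\rho$ is upper triangular and unipotent mod $p^k$. Put $n=\lfloor k/2\rfloor$. After conjugation by $\operatorname{diag}(p^n,1)$, it is trivial mod $p^n$. Corollary \ref{bound-cor} gives $p^n\leq12\chi$ when $p^n\geq3$, and the inequality is trivial otherwise.

(2) If every $\delta_\beta(\rho)$ vanished, the integral monodromy of $A$ would be unitary, and hence finite. So $0<\delta_\beta(\rho)\leq\chi/2<p$ for some $\beta$, by Lemma \ref{arakelov-lemma}. Apply Corollary \ref{image-cor}, and then Dickson's classification of the subgroups of $SL_2$ over a finite field.
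\end{proof}

\subsection{Sharpness and examples}

\begin{example}
The universal elliptic curve over $Y(N)$, for $N\geq3$, has
$$\delta=\frac{N^3}{24}\prod_{p\mid N}(1-p^{-2}).$$
For a prime $N=p\geq5$, this is divisible by $p$ exactly once. So Theorem \ref{main-theorem} is sharp at prime level. For $N=3$ and $N=4$ we get $\delta=1$ and $\delta=2$. The best possible constant in the theorem is therefore $6$, $12$ or $24$.
\end{example}

\begin{example}
On $Y_1(p)$, for $p\geq5$, we have $\delta=(p^2-1)/24$, which is prime to $p$. The monodromy is unipotent mod $p$, and it becomes trivial mod $\sqrt p$ after conjugation over $\Q_p(\sqrt p)$. So the congruence does not extend to fractional levels.
\end{example}

The next two examples show that the congruence has neither a topological explanation nor one valid in all characteristics.

\begin{example}
Let $g\geq2$, and let $\widetilde\Gamma$ be the preimage of $\Gamma(N)\subset Sp_{2g}(\Z)$ in the universal cover of $Sp_{2g}(\mathbb R)$. Deligne \cite{deligne} proved that every finite index subgroup of $\widetilde\Gamma$ contains the central subgroup $2\Z$. So $2\Z$ dies in the abelianization of $\widetilde\Gamma$.

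By the five-term exact sequence, there are a closed oriented surface $\Sigma$ and a homomorphism $\pi_1(\Sigma)\to\Gamma(N)$ for which the Hodge class has degree $2$. Suppose $N\nmid48$. Then Theorem \ref{main-theorem} shows that this homomorphism is not the monodromy of a principally polarized abelian scheme, for any complex structure on $\Sigma$.
\end{example}

\begin{example}
In characteristic $\ell>2$, Moret-Bailly \cite{moret-bailly} constructed an abelian surface over $\mathbb P^1$ whose Hodge bundle has degree $\ell-1$. It has full level $N$ structure for every $N$ prime to $\ell$. So the congruence fails in positive characteristic.
\end{example}

We close with three questions which our method leaves open.

\begin{question}
Can the bound of Corollary \ref{bound-cor} be made independent of $r$? This would combine the uniformity of \cite{litt1} with ours.
\end{question}

\begin{question}
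The modular curve $Y(p^n)$ has $v_p(\delta)=3n-2$ for $p\geq5$. Is $v_p(\delta)\geq3n-O(1)$ in Theorem \ref{local-theorem}?
\end{question}

\begin{question}
Does $N$ divide $24\delta$ for every polarizable integral variation of Hodge structure on a curve which is trivial mod $N\geq3$? By Theorem \ref{main-theorem}, a counterexample could not be cut out of the cohomology of a smooth projective family by algebraic correspondences.
\end{question}

\end{document}
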